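\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{tikz-cd}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{applemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\runin}[1]{\refstepcounter{subsection}\par\medskip
\noindent{\bf\thesubsection\ #1.}\ }
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
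\newcommand{\cO}{\mathcal{O}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\id}{id}

\begin{document}

\begin{center}
{\bf\LARGE Torsion automorphisms of affine varieties\\[4pt]
without torus actions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\begin{minipage}{12.5cm}
{\small {\bf Abstract.} In characteristic zero, we construct for each $r\ge 1$ a smooth rational affine variety of dimension $r+4$ which has a free action of $(\QQ/\ZZ)^r$ and no nontrivial action of the multiplicative group. Over $\Qbar$, the same variety is the total space of a smooth family whose closed fibres are all isomorphic and which no dominant base change trivializes. Hence the generic equivalence theorem of Kraft and Russell does not extend to all algebraically closed fields.}
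\end{minipage}
\end{center}

{\let\thefootnote\relax
\footnotetext{2020 Mathematics Subject Classification: Primary: 14R20, Secondary: 14J50, 14R25, 19C20}
\footnotetext{Keywords: affine variety, automorphism of finite order, torus action, isotrivial family, Steinberg symbol}}

\section{Introduction}

\runin{Context and motivation}
The points of finite order are dense in a torus, so an action of a torus is determined by the action of its torsion subgroup. Conversely, one expects a variety with many automorphisms of finite order to owe them to a connected algebraic group. For projective varieties in characteristic zero this is so, because the finite subgroups of the component group of the automorphism group scheme have bounded order, see \cite{MZ18}. A connected algebraic group acting faithfully on an affine variety is linear, and the expectation takes the following form.

\medskip
\noindent{\bf Question A.} {\em Let $X$ be an affine variety over an algebraically closed field of characteristic zero, with automorphisms of arbitrarily large finite order. Does $\GG_m$ act nontrivially on $X$?}
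\medskip

The difficulty is that these automorphisms may have unbounded degree, so that one cannot take their closure in a group of finite type. The same difficulty arises for isomorphisms between the fibres of a family. The generic equivalence theorem of Kraft and Russell \cite{KR14} says that two affine morphisms of finite type to a variety, with isomorphic fibres over each closed point, become isomorphic after a dominant base change of finite degree. It assumes that the algebraically closed ground field has infinite transcendence degree over the prime field, and leaves the other fields open.

\medskip
\noindent{\bf Question B.} {\em Does the generic equivalence theorem hold over every algebraically closed field, in particular over $\Qbar$?}
\medskip

We answer both questions in the negative, by means of one explicit variety.

\runin{Main results}
We fix an algebraically closed field $k$ of characteristic zero, and we write $\Qbar$ for the algebraic closure of $\QQ$ in $k$. Varieties are integral, separated and of finite type over $k$. We use the following terms.
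\begin{itemize}
\item[(i)] A morphism $Y\to U$ of varieties is a {\em trivial family} if $Y$ is $U$-isomorphic to a product $Y'\times U$.
\item[(ii)] An {\em algebraic family of automorphisms} of $X$ is a $U$-automorphism of $X\times U$, where $U$ is a variety. The members of those families which contain the identity generate a normal subgroup $\Aut^\circ(X)$ of $\Aut(X)$, the {\em identity component} of \cite{Ra64}.
\end{itemize}
Let $r\ge 1$, let $T=\GG_m^r$, and let $T_{\tors}\simeq(\QQ/\ZZ)^r$ be the torsion subgroup of $T(k)$. The first theorem is proved in \ref{prop:torsion}, \ref{prop:components} and \ref{prop:notorus}.

\begin{theorem}\label{thA}
There exist a smooth rational affine variety $X$ of dimension $r+4$ and a smooth surjective morphism $p:X\to T$, both defined over $\QQ$, with the following properties over $k$.
\begin{itemize}
\item[\rm(1)] The action of $T_{\tors}$ on $T$ by translations lifts to $X$. In particular $(\QQ/\ZZ)^r$ acts freely on $X$.
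\item[\rm(2)] Every action of $\GG_m$ on $X$ is trivial. Equivalently, every connected algebraic group acting faithfully on $X$ is unipotent.
\item[\rm(3)] The homomorphism $T_{\tors}\to\Aut(X)/\Aut^\circ(X)$ is injective.
\end{itemize}
\end{theorem}

The second theorem concerns the same morphism; see \ref{prop:algebraic} and \ref{coro:nontrivial}.

\begin{theorem}\label{thB}
The morphism $p:X\to T$ also satisfies:
\begin{itemize}
\item[\rm(1)] The fibres of $p$ over the points of $T(\Qbar)$ are all isomorphic.
\item[\rm(2)] There is no dominant morphism of varieties $U\to T$ such that $X\times_TU\to U$ is a trivial family.
\end{itemize}
\end{theorem}

Thus for $k=\Qbar$, the morphism $p$ and the projection $p^{-1}(1)\times T\to T$ give a counterexample to generic equivalence. When $r=1$ these are smooth families of affine fourfolds over a curve.

\runin{Main ideas of the proofs}
We start from an open subset $S$ of the plane and a triangle of lines $D\subset S$. A matrix in $\SL_2(\cO(D))$ tells how to glue two copies of $S\times\Aff^2$ over $S\smallsetminus D$. The result is a smooth affine variety, which does not change when the matrix is multiplied by one that extends to $S$. Think of a matrix on $D$ as a loop in $\SL_2$. Commutators of diagonal matrices give loops $\lambda(t,\pi)$ which, up to loops that extend, are multiplicative in $t$ and in $\pi$. For $r=1$, our variety is the family of gluings defined by $\lambda(t,3)$, with $t\in\GG_m$.

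Since $\lambda(t,3)$ is equivalent to $\lambda(t^n,3^{1/n})$, this family is a pullback along $t\mapsto t^n$ for every $n$. This gives the action of the roots of unity. The vanishing of $K_2(\Qbar)$ gives the isomorphisms between fibres. In the other direction, we show that a nontrivial action of $\GG_m$, or a trivialization, produces two disjoint sections, and that these force the loop to extend to $S$ for a nonconstant value of $t$. Such an extension is obstructed by a line bundle of infinite order on $D$.

\runin{Comments on related work}
Wright \cite{Wr79} found infinite abelian torsion groups of automorphisms of the affine plane which lie in no torus. The plane has of course other torus actions. We know of no earlier affine variety with unbounded torsion and no torus action at all. For closed manifolds and circle actions the analogous phenomenon is known, from the mapping tori of Cappell, Weinberger and Yan \cite{CWY13}; see Mundet i Riera \cite{Mu24}. We borrow from that setting the idea of producing finite symmetries from roots of a monodromy. Our obstruction is however not of a homotopical nature, see Remark~\ref{rem:stable}.

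The ingredients of the construction are classical. Affine varieties which are torsors over a nonseparated scheme go back to Danielewski \cite{Da89} and Fieseler \cite{Fi94}, and were studied in higher dimension by Dubouloz \cite{Du07}. Polynomial paths and loops of matrices are those of Karoubi and Villamayor \cite{KV71}. Symbols are defined by commutators as in Milnor \cite{Mi71}, and the link between $K_2$ of a field and matrices on singular plane curves is in Krusemeyer \cite{Kr73}. The line bundle that we use is the determinant of Bass's boundary map (\cite{Ba68}, Chap.~XII).

We do not know whether Question~A has a negative answer in dimension less than five, or for varieties without nontrivial $\GG_a$-actions. We do not treat Question~B over fields other than $\Qbar$.

\runin{Organization of the paper}
Section~\ref{sec:gluing} describes the gluing. In Section~\ref{sec:loops} we define $X$ and produce its symmetries, and in Section~\ref{sec:absence} we prove the three nonexistence statements. The appendix contains a lemma on matrices of Laurent series.

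\tableofcontents

\section{Plane bundles over a doubled triangle}\label{sec:gluing}

In Subsection~\ref{ss:construction} we attach an affine scheme to a matrix on a triangle. In Subsection~\ref{ss:split} we show how to read on this scheme whether the matrix extends to the ambient surface.

\subsection{The gluing construction}\label{ss:construction}

\begin{notation}\label{nota}
We set
\[
S=\Spec k\Big[x,y,\frac{1}{(x+1)(x-2)(y+1)(y-2)}\Big],\qquad f=xy(1-x-y).
\]
Let $D\subset S$ be the curve $f=0$ and let $A=\cO(D)$. The curve $D$ is the union of $L=\{x+y=1\}$ and $V=\{xy=0\}$, which meet transversally at $P_0=(0,1)$ and $P_1=(1,0)$. The third vertex of the triangle is $P_2=(0,0)$. Each of the three sides is isomorphic, by means of $x$ or $y$, to $\Aff^1\smallsetminus\{-1,2\}$, with its two vertices at $0$ and $1$. Note that $D$ is connected and that $\Pic(S)=0$. For a $k$-algebra $R$ we write $S_R$, $D_R$ and $A_R$ for the base changes to $R$.
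\end{notation}

\begin{construction}\label{constr}
Let $R$ be a $k$-algebra and $g\in\SL_2(A_R)$. Choose a vector $\rho\in\cO(S_R)^2$ lifting the first column of $g$. Let $Y^0$ and $Y^1$ be two copies of $S_R\times\Aff^2$, with vectors of fibre coordinates $v$ and $w$. We define the $S_R$-scheme $Y(g)$ by gluing them over $\{f\ne 0\}$ according to
\[
v-w=\rho/f.
\]
We call $Y^0,Y^1$ the {\em charts} of $Y(g)$. The preimage of $D_R$ is the disjoint union of two closed subschemes $Z^0\subset Y^0$ and $Z^1\subset Y^1$, each isomorphic to $D_R\times\Aff^2$, and $Y^i=Y(g)\smallsetminus Z^{1-i}$.

Replacing $\rho$ by $\rho+f\theta$ amounts to translating $v$ by $\theta$. Hence the $S_R$-scheme $Y(g)$ with its charts depends only on $g$, up to isomorphism. Its formation commutes with base change in $R$.
\end{construction}

\begin{lemma}\label{lem:affine}
Let $g\in\SL_2(A_R)$.
\begin{itemize}
\item[\rm(1)] The scheme $Y(g)$ is affine, and $Y(g)\to S_R$ is smooth and surjective of relative dimension $2$. If $\Spec R$ is a variety, then $Y(g)$ is a variety birational to $\Aff^4_R$.
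\item[\rm(2)] For $\Gamma\in\SL_2(\cO(S_R))$ there is an $S_R$-isomorphism $Y(g)\simeq Y(\Gamma_{|D}\,g)$ respecting the charts.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Only affineness needs an argument. The vector $z=fv=fw+\rho$ is regular on $Y(g)$ and defines a morphism $Y(g)\to S_R\times\Aff^2$. The first column of $g$ is unimodular, so there is a linear form $\ell$ with coefficients in $\cO(S_R)$ such that $\ell(\rho)\equiv 1$ modulo $f$. The function $\ell(z)$ is equal to $0$ on $Z^0$ and to $1$ on $Z^1$. Therefore the preimage of the affine open $\{\ell\ne 1\}$ of $S_R\times\Aff^2$ is a principal open of $Y^0$, and the preimage of $\{\ell\ne 0\}$ is a principal open of $Y^1$. These two opens cover $S_R\times\Aff^2$. Thus the morphism is affine, and so is $Y(g)$.

(2) Use the lift $\Gamma\rho$ and the maps $v\mapsto\Gamma v$, $w\mapsto\Gamma w$.
\end{proof}

\subsection{Splittings and trivial families}\label{ss:split}

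\begin{definition}
We say that $Y(g)$ is {\em split} if there are sections $s_0:S_R\to Y^0$ and $s_1:S_R\to Y^1$ whose images in $Y(g)$ are disjoint.
\end{definition}

This property is stable by base change in $R$.

\begin{lemma}\label{lem:split}
The scheme $Y(g)$ is split if and only if $g$ lifts to $\SL_2(\cO(S_R))$. In this case $Y(g)\simeq Y(1)$ over $S_R$.
\end{lemma}

\begin{proof}
Sections of $Y^0$ and $Y^1$ are given by vectors $v_0,w_0\in\cO(S_R)^2$. They do not meet over $D_R$. Over $\{f\ne0\}$ they meet exactly at the zeros of the vector $\rho-f(v_0-w_0)$, and this vector has no zero on $D_R$. Hence $Y(g)$ is split if and only if the first column of $g$ has a unimodular lift.

A lift of $g$ provides such a vector. Conversely, a unimodular lift is the first column of a matrix $\Gamma\in\SL_2(\cO(S_R))$. Then $\Gamma_{|D}^{-1}\,g$ is upper triangular unipotent. Such a matrix lifts, hence so does $g$. The last assertion follows from Lemma~\ref{lem:affine}(2).
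\end{proof}

We removed four lines from the plane in order to make the projection to $S$ rigid. To exploit this we use Rosenlicht's lemma \cite{Ro61}: {\em every invertible function on a product of two varieties is the product of invertible functions on the factors.}

\begin{lemma}\label{lem:rigid}
Let $U=\Spec R$ be an affine variety and $g\in\SL_2(A_R)$. Assume that $Y(g)\to U$ is a trivial family and that its fibre $Y(g(u_0))$ is split for some $u_0\in U(k)$. Then $Y(g)$ is split.
\end{lemma}

\begin{proof}
Let $Y'=Y(g(u_0))$ and choose a $U$-isomorphism $\varphi:Y'\times U\to Y(g)$. After composing with an automorphism of $Y'$, we may assume that $\varphi$ is the identity over $u_0$. By Rosenlicht's lemma and this normalization, there are $a,b\in R^\times$ with
\[
\varphi^*(x+1)=a\,(x+1),\qquad \varphi^*(x-2)=b\,(x-2).
\]
Subtracting, we find $3=(a-b)x+a+2b$. Since $1$ and $x$ are linearly independent over $R$, this gives $a=b=1$, that is, $\varphi^*x=x$. In the same way $\varphi^*y=y$, so $\varphi$ is a morphism over $S\times U$.

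In particular $\varphi$ identifies the preimages of $D\times U$. On each side this preimage has two connected components, namely $Z^0$ and $Z^1$. Looking over $u_0$ we see that $\varphi$ maps $Z^i$ to $Z^i$. Thus it respects the charts, and it carries a splitting of $Y'\times U$ to a splitting of $Y(g)$.
\end{proof}

\section{Loops of matrices and the action of torsion points}\label{sec:loops}

We now choose the matrix $g$. Subsection~\ref{ss:symbol} provides a bimultiplicative family of loops. We use it in Subsections~\ref{ss:X} and~\ref{ss:alg} to prove item~(1) of the two theorems.

\subsection{The commutator symbol}\label{ss:symbol}

\begin{definition}
Let $R$ be a ring. Inside $\SL_2(R[x])$ we consider the subgroups
\begin{align*}
P(R)&=\{\alpha\ ;\ \alpha(0)=1\},\\
\Omega(R)&=\{\alpha\ ;\ \alpha(0)=\alpha(1)=1\},\\
N(R)&=\{\Gamma(x,1-x)\ ;\ \Gamma\in\SL_2(R[x,y]),\ \Gamma\equiv 1 \bmod xy\}
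\end{align*}
of {\em paths}, {\em loops} and {\em null loops}.
\end{definition}

These are normal subgroups of $\SL_2(R[x])$, functorial in $R$, and we have $N(R)\subset\Omega(R)\subset P(R)$. We write $[a,b]=aba^{-1}b^{-1}$.

\begin{lemma}\label{lem:commute}
Let $\alpha,\beta\in\SL_2(R[x])$ with $\alpha(0)=1$ and $\beta(1)=1$. Then $[\alpha,\beta]\in N(R)$. In particular, the kernel $\Omega(R)/N(R)$ of the evaluation map
\[
P(R)/N(R)\longrightarrow\SL_2(R),\qquad\alpha\longmapsto\alpha(1)
\]
is central.
\end{lemma}

\begin{proof}
The matrix $\Gamma=[\alpha(x),\beta(1-y)]$ is congruent to $1$ modulo $x$ and modulo $y$, hence modulo $xy$. Its restriction to $y=1-x$ is $[\alpha,\beta]$.
\end{proof}

For $u\in R^\times$ let $h(u)=\diag(u,u^{-1})$. With the usual notation for elementary matrices, set
\[
\eta_u=e_{21}\big((u^{-1}-1)x\big)\,e_{12}(x)\,e_{21}\big((u-1)x\big)\,e_{12}(-u^{-1}x).
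\]
Multiplying out, we find $\eta_u(0)=1$ and $\eta_u(1)=h(u)$. Since diagonal matrices commute, for all $u,u'\in R^\times$ we obtain a loop
\[
\lambda(u,u')=[h(u),\eta_{u'}]\in\Omega(R).
\]
We denote its class modulo $N(R)$ by $\langle u,u'\rangle$.

\begin{lemma}\label{lem:bimult}
The class $\langle u,u'\rangle$ is the commutator of any two lifts of $h(u)$ and $h(u')$ to $P(R)/N(R)$. It is multiplicative in $u$ and in $u'$.
\end{lemma}

\begin{proof}
Write $h(u)=\eta_u\beta$, so that $\beta(1)=1$. By Lemma~\ref{lem:commute}, the elements $\beta$ and $\eta_{u'}$ commute modulo $N(R)$. Hence $\lambda(u,u')\equiv[\eta_u,\eta_{u'}]$. As the kernel of evaluation is central, this commutator does not depend on the lifts. Finally, in a central extension of an abelian group, here $h(R^\times)$, the commutator pairing is bimultiplicative.
\end{proof}

\subsection{The variety and its torsion automorphisms}\label{ss:X}

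Let $R$ be a $k$-algebra. For $\gamma\in\Omega(R)$, let $\hat\gamma\in\SL_2(A_R)$ be the matrix equal to $\gamma(x)$ on $L$ and to $1$ on $V$. It is well defined, because the two prescriptions agree at $P_0$ and $P_1$. The map $\gamma\mapsto\hat\gamma$ is a homomorphism. If $\gamma=\Gamma(x,1-x)$ is a null loop, then $\hat\gamma=\Gamma_{|D}$. Thus Lemmas~\ref{lem:affine}(2) and~\ref{lem:split} give the following.

\begin{lemma}\label{lem:homotopy}
Up to isomorphism over $S_R$, the scheme $Y(\hat\gamma)$ depends only on the class of $\gamma$ modulo $N(R)$. It is split if this class is trivial.\qed
\end{lemma}

\begin{definition}\label{def:X}
Let $t_1,\dots,t_r$ be the coordinates on $T$ and let $\pi_1,\dots,\pi_r$ be distinct odd prime numbers. We set
\[
\gamma=\lambda(t_1,\pi_1)\cdots\lambda(t_r,\pi_r)\in\Omega(\cO(T)),\qquad X=Y(\hat\gamma).
\]
We denote by $p:X\to T$ the projection and by $X_c$ its fibre over $c\in T(k)$.
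\end{definition}

By Lemma~\ref{lem:affine}, the scheme $X$ is a smooth rational affine variety of dimension $r+4$, and $p$ is smooth and surjective. All the data are defined over $\QQ$. Since $\lambda(1,\pi_i)=1$, the fibre $X_1$ is split.

\begin{proposition}\label{prop:torsion}
There is a homomorphism $T_{\tors}\to\Aut(X)$, $\zeta\mapsto\sigma_\zeta$ such that $p\circ\sigma_\zeta=\zeta\cdot p$ for all $\zeta$.
\end{proposition}

\begin{proof}
Choose $\pi_{i,n}\in k^\times$ with $\pi_{i,1}=\pi_i$ and $\pi_{i,n}^n=\pi_{i,n-1}$ for $n\ge 2$. Let
\[
\gamma_n=\prod_i\lambda(t_i,\pi_{i,n}),\qquad W_n=Y(\hat\gamma_n),
\]
so that $W_1=X$. By Lemma~\ref{lem:bimult} we have
\[
\langle t_i^n,\pi_{i,n}\rangle=\langle t_i,\pi_{i,n}\rangle^n=\langle t_i,\pi_{i,n-1}\rangle.
\]
Thus the pullback of $\gamma_n$ by the $n$-th power map $[n]:T\to T$ is congruent to $\gamma_{n-1}$ modulo null loops. By Lemma~\ref{lem:homotopy} we can choose cartesian squares
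\[
\begin{tikzcd}
X=W_1\ar[r]\ar[d,"p"'] & W_2\ar[r]\ar[d] & W_3\ar[r]\ar[d] & \cdots\\
T\ar[r,"{[2]}"] & T\ar[r,"{[3]}"] & T\ar[r,"{[4]}"] & \cdots
\end{tikzcd}
\]
and these identify $X$ with $W_n\times_{T,[n!]}T$. If $\zeta^{n!}=1$, there is therefore a unique automorphism $\sigma_\zeta$ of $X$ over $W_n$ such that $p\circ\sigma_\zeta=\zeta\cdot p$. An automorphism over $W_n$ is also an automorphism over $W_{n+1}$. By uniqueness, $\sigma_\zeta$ does not depend on $n$, and $\sigma_{\zeta\zeta'}=\sigma_\zeta\sigma_{\zeta'}$.
\end{proof}

\subsection{The fibres over algebraic points}\label{ss:alg}

We shall use two known results, which are not needed for Theorem~\ref{thA}.
\begin{itemize}
\item[(i)] For an algebraically closed field $F$, the group $\SL_2(F)$ is perfect, with Schur multiplier $K_2(F)$. This is the theorem of Matsumoto and Moore \cite{Ma69}, \cite{Mo68}. Their presentation of the multiplier reduces to that of $K_2(F)$ when all elements of $F$ are squares.
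\item[(ii)] We have $K_2(\Qbar)=0$. Indeed, $K_2$ of a number field is a torsion group (Garland \cite{Ga71}), and $K_2$ of an algebraically closed field is uniquely divisible (Bass and Tate \cite{BT73}).
\end{itemize}

\begin{proposition}\label{prop:algebraic}
For each $c\in T(\Qbar)$ the fibre $X_c$ is split, hence isomorphic to $X_1$.
\end{proposition}

\begin{proof}
The evaluation map $P(\Qbar)/N(\Qbar)\to\SL_2(\Qbar)$ is surjective, because elementary matrices generate the target. By Lemma~\ref{lem:commute} it is a central extension, and by (i) and (ii) it has a homomorphic section. Commuting elements of $\SL_2(\Qbar)$ thus have commuting lifts. By Lemma~\ref{lem:bimult}, each $\lambda(c_i,\pi_i)$ lies in $N(\Qbar)\subset N(k)$. We conclude by Lemma~\ref{lem:homotopy}.
\end{proof}

\section{Absence of trivializations and of torus actions}\label{sec:absence}

The remaining statements all come from Proposition~\ref{prop:nonsplit}. Those on trivial families follow at once. For torus actions, an additional study of the fixed locus is needed.

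\subsection{The obstruction to splitting}

For an affine variety $U$ and a morphism $c:U\to T$, the pullback $X\times_TU$ is the scheme $Y(c^*\hat\gamma)$, so it makes sense to ask whether it is split.

\begin{proposition}\label{prop:nonsplit}
Let $U$ be an affine variety and $c:U\to T$ a morphism. If $X\times_TU$ is split, then $c$ is constant.
\end{proposition}

The proof uses line bundles on $D$. For $a\in k^\times$ we consider the invertible $A$-module
\[
M_a=\big\{(\phi,\psi)\in\cO(L)\times\cO(V)\ ;\ \psi(P_0)=\phi(P_0),\ \psi(P_1)=a\,\phi(P_1)\big\}.
\]
Multiplication induces isomorphisms $M_a\otimes M_b\simeq M_{ab}$.

\begin{lemma}\label{lem:pic}
If $M_a$ is trivial, then $a$ is an integral power of $2$.
\end{lemma}

\begin{proof}
A generator of $M_a$ is a pair $(\phi,\psi)$ of invertible functions, and then
\[
a=\frac{\psi(P_1)}{\psi(P_2)}\cdot\frac{\psi(P_2)}{\psi(P_0)}\cdot\frac{\phi(P_0)}{\phi(P_1)}.
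\]
By~\ref{nota}, each of the three factors has the form $(\theta(1)/\theta(0))^{\pm1}$ for an invertible function $\theta$ on $\Aff^1\smallsetminus\{-1,2\}$. Such a function is a scalar multiple of $(s+1)^i(s-2)^j$, where $s$ is the coordinate. Hence $\theta(1)/\theta(0)=2^{i-j}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonsplit}]
Assume that $c$ is not constant. Then there is an irreducible curve in $U$ on which some coordinate of $c$ is nonconstant. This coordinate has a pole on the smooth projective model of the curve. Completing at the pole, we obtain a $k$-algebra map $\cO(U)\to k((\tau))$ such that the images $c_1,\dots,c_r$ of the coordinates have valuations $m_1,\dots,m_r$ not all zero.

Let $g\in\SL_2(A((\tau)))$ be the image of $c^*\hat\gamma$. By Lemma~\ref{lem:split} it lifts to $\SL_2(\cO(S)((\tau)))$. We apply the homomorphism
\[
\delta:\GL_2(A((\tau)))\longrightarrow\Pic(A)
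\]
of Lemma~\ref{lem:delta}. Since $\delta$ is functorial in the ring and $\Pic(S)=0$, the class $\delta(g)$ is trivial.

We now compute this class directly. Let $\pi\in k^\times$ and $e_0=\diag(1,0)$. The matrices $\eta_\pi(0)$ and $\eta_\pi(1)$ are diagonal, so there is an idempotent $2\times2$ matrix $e$ over $A$ equal to $\eta_\pi e_0\eta_\pi^{-1}$ on $L$ and to $e_0$ on $V$. Let $\varepsilon$ be the first basis vector. The image of $e$ is generated by $\eta_\pi\varepsilon$ on $L$ and by $\varepsilon$ on $V$. The vector $\eta_\pi\varepsilon$ takes the value $\varepsilon$ at $P_0$ and the value $\pi\varepsilon$ at $P_1$. Hence
\[
eA^2\simeq M_\pi,\qquad (1-e)A^2\simeq M_\pi^{-1},
\]
where the second isomorphism follows from the first by taking determinants.

For $u\in k((\tau))^\times$ of valuation $m$ we have
\[
\widehat{\lambda(u,\pi)}=h(u)\cdot\big(u^{-1}e+u(1-e)\big),
\]
as one checks separately on $L$ and on $V$. By Lemma~\ref{lem:delta}(2), the map $\delta$ sends $h(u)$ to the trivial class and the second factor to $M_\pi^{-m}\otimes M_\pi^{-m}$. Taking the product over $i$, we find
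\[
\delta(g)=M_a\qquad\mbox{with}\qquad a=\pi_1^{-2m_1}\cdots\pi_r^{-2m_r}.
\]
The $\pi_i$ are distinct odd primes and the $m_i$ are not all zero, so $a$ is not a power of $2$. This contradicts Lemma~\ref{lem:pic}.
\end{proof}

\subsection{Trivial families and the identity component}

\begin{corollary}\label{coro:nontrivial}
Let $U$ be a variety and $c:U\to T$ a morphism such that $X\times_TU\to U$ is a trivial family. If $X_{c(u_0)}$ is split for some $u_0\in U(k)$, then $c$ is constant. In any case, $c$ is not dominant.
\end{corollary}

\begin{proof}
For the first assertion we may replace $U$ by an affine open neighbourhood of $u_0$. Then $X\times_TU$ is split by Lemma~\ref{lem:rigid}, and Proposition~\ref{prop:nonsplit} applies. If $c$ were dominant, its image would contain a point of the dense set $T(\Qbar)$. By Proposition~\ref{prop:algebraic} and the first assertion, $c$ would then be constant, which is absurd.
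\end{proof}

Together with Proposition~\ref{prop:algebraic}, this proves Theorem~\ref{thB}.

\begin{proposition}\label{prop:components}
Every $\sigma\in\Aut^\circ(X)$ satisfies $p\circ\sigma=p$. Consequently $T_{\tors}$ injects into $\Aut(X)/\Aut^\circ(X)$.
\end{proposition}

\begin{proof}
Let $\Phi$ be an algebraic family of automorphisms of $X$, parametrized by a variety $U$, with $\Phi_{u_0}=\id$. By Rosenlicht's lemma we have $\Phi^*t_i=c_i\,t_i$ for invertible functions $c_i$ on $U$ with $c_i(u_0)=1$. They define a morphism $c:U\to T$, and $\Phi$ restricts to a $U$-isomorphism
\[
X_1\times U\longrightarrow X\times_{T,c}U.
\]
Since $X_1$ is split, the first assertion of Corollary~\ref{coro:nontrivial} shows that $c=1$. Hence $p\circ\Phi_u=p$ for all $u$, and the same holds for the group generated by such automorphisms. The last assertion follows from the relation $p\circ\sigma_\zeta=\zeta\cdot p$.
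\end{proof}

\subsection{Actions of the multiplicative group}

We shall use the following three results.
\begin{itemize}
\item[(i)] If $\GG_m$ acts over $B$ on a smooth separated $B$-scheme of finite type, then the fixed locus is a closed subscheme, smooth over $B$, whose formation commutes with base change (\cite{CGP15}, Prop.~A.8.10).
\item[(ii)] Over an algebraically closed field of characteristic zero, every action of $\GG_m$ on $\Aff^2$ is diagonal in suitable coordinates (Gutwirth \cite{Gu62}).
\item[(iii)] Let $B$ be a smooth variety and $C\to B$ a faithfully flat affine morphism of finite type, with generic fibre $\Aff^1$ and geometrically integral fibres. Then $C$ is a Zariski locally trivial $\Aff^1$-bundle (Kambayashi and Miyanishi \cite{KM78}, Th.~1).
\end{itemize}
In characteristic zero the affine line has no nontrivial forms. Moreover an $\Aff^1$-bundle over a reduced base is a torsor under a line bundle. Thus (iii) implies that {\em over a smooth affine variety, a flat affine morphism of finite type whose geometric fibres are affine lines has a section}.

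\begin{proposition}\label{prop:notorus}
Every action of $\GG_m$ on $X$ is trivial.
\end{proposition}

\begin{proof}
Assume given a nontrivial action. Let $B=S\times T$ and let $X^0,X^1$ be the charts of $X$, both isomorphic to $B\times\Aff^2$.

\medskip
\noindent{\em Step 1: the action is over $B$ and preserves the charts.}
By Proposition~\ref{prop:components}, the functions $t_i$ are invariant. The action defines a $\ZZ$-grading of the domain $\cO(X)$, in which all units are homogeneous. The units $x+1$ and $x-2$ differ by a nonzero constant, so both have degree $0$. Hence $x$ is invariant, and likewise $y$. Since $\GG_m$ is connected, it preserves the two connected components $Z^0,Z^1$ of $\{f=0\}$, and therefore their complements.

\medskip
\noindent{\em Step 2: the fixed locus has relative dimension $1$.}
Let $F^i\subset X^i$ be the fixed locus. By (i) and (ii), the morphism $F^i\to B$ is smooth, and each of its geometric fibres is the origin, an axis or the whole plane in suitable coordinates. This morphism is open with irreducible fibres, so $F^i$ is irreducible and has constant relative dimension. The schemes $F^0$ and $F^1$ agree over $\{f\ne 0\}$, so they have the same relative dimension $d$.

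As the action is nontrivial, $d\ne 2$. If $d=0$, then $F^0$ and $F^1$ map isomorphically to $B$. They are two sections of the separated morphism $X\to B$ which agree on a dense open subset, hence they are equal. This is impossible, since over $D\times T$ the first lies in $Z^0$ and the second in $Z^1$. Thus $d=1$.

\medskip
\noindent{\em Step 3: conclusion.}
The ring $\cO(X^1)$ is factorial, so the ideal of the prime divisor $F^1$ is generated by a function $q$. On each geometric fibre of $X^1\to B$, the function $q$ generates the ideal of a coordinate axis, so it is itself a coordinate. It follows that the hypersurface $C=\{q=1\}\subset X^1$ is flat over $B$, and that its geometric fibres are affine lines.

By the consequence of (iii) recorded above, there are sections $s_0:B\to F^0$ and $s_1:B\to C$. The image of $s_0$ consists of fixed points and the image of $s_1$ contains none. Hence $X$ is split. This contradicts Proposition~\ref{prop:nonsplit}, applied to the identity of $T$.
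\end{proof}

A connected algebraic group acting faithfully on an affine variety is linear, and it is unipotent exactly when it contains no copy of $\GG_m$. The proof of Theorem~\ref{thA} is now complete.

\begin{remark}\label{rem:stable}
The obstruction disappears after multiplication by a plane. Let $\tilde B$ be the scheme obtained by gluing two copies of $B$ along $\{f\ne0\}$. By construction, $X$ and $X_1\times T$ are $\GG_a^2$-torsors over $\tilde B$. Both are affine, so their fibre product over $\tilde B$ is a trivial torsor over each of them. This is Danielewski's argument, and it gives an isomorphism
\[
X\times\Aff^2\simeq X_1\times T\times\Aff^2
\]
over $T$. In particular $X$ is $\Aff^1$-homotopy equivalent to an affine variety of the same dimension on which $T$ acts freely.
\end{remark}

\appendix

\section{A determinant for matrices of Laurent series}

The homomorphism below is, up to sign, the determinant of the boundary map from $K_1$ to $K_0$; compare \cite{Ba68}, Chap.~XII. We give a direct construction, since only two of its properties are needed.

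\begin{applemma}\label{lem:delta}
For every commutative $k$-algebra $E$ there is a group homomorphism $\delta:\GL_2(E((\tau)))\to\Pic(E)$ with the following properties.
\begin{itemize}
\item[\rm(1)] It is functorial in $E$.
\item[\rm(2)] If $e$ is an idempotent $2\times 2$ matrix over $E$ whose image $M$ has rank one, then $\delta(ue+1-e)=M^{\otimes\val(u)}$ for all $u\in k((\tau))^\times$.
\end{itemize}
\end{applemma}

\begin{proof}
Let $\Lambda=E[[\tau]]^2$. We first consider a matrix $g\in\GL_2(E((\tau)))$ with $g\Lambda\subset\Lambda$. As an $E$-module, $\Lambda$ is a direct summand of $E((\tau))^2$, hence so is $g\Lambda$. It follows that $\Lambda=g\Lambda\oplus Q$ for some $E$-submodule $Q$. Choose $n$ such that $\tau^ng^{-1}$ has entries in $E[[\tau]]$. Then $\tau^n\Lambda\subset g\Lambda$, so $Q$ is a direct summand of the finite free module $\Lambda/\tau^n\Lambda$. Thus $\Lambda/g\Lambda$ is finitely generated and projective, and we set
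\[
\delta(g)=\det(\Lambda/g\Lambda).
\]
If also $g'\Lambda\subset\Lambda$, the exact sequence
\[
0\longrightarrow\Lambda/g'\Lambda\stackrel{g}{\longrightarrow}\Lambda/gg'\Lambda\longrightarrow\Lambda/g\Lambda\longrightarrow0
\]
shows that $\delta(gg')=\delta(g)\otimes\delta(g')$. The scalar matrix $\tau$ has trivial class. We may therefore extend $\delta$ to a homomorphism on the whole group by setting $\delta(g)=\delta(\tau^mg)$ for $m$ large.

(1) With $g$ and $n$ as above, $\Lambda/g\Lambda$ is the cokernel of $g$ acting on $(E[\tau]/\tau^n)^2$. Its formation commutes with base change.

(2) Both sides are multiplicative in $u$, so we may assume that $m=\val(u)\ge0$. Then the cokernel of $ue+1-e$ on $\Lambda$ is $M\otimes_kk[\tau]/\tau^m\simeq M^{\oplus m}$, whose determinant is $M^{\otimes m}$.
\end{proof}

\end{document}
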